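\documentclass[12pt]{amsart}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\PP}{\mathbb P}

\title{Linear series and systoles of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract.} {\it We prove that every conformal metric on the normalization of a plane curve of degree $d$ and geometric genus $g\ge1$ has homological systole at most $c\log(d^2/g)\sqrt{\Area/g}$. Hence the largest Fubini--Study systole of a smooth plane curve of degree $d$ has order exactly $1/\sqrt d$. The proof also restricts the curves that a smooth plane curve can cover.}

\section{Introduction and Statement of Results}

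Let $Y$ be a compact connected Riemann surface of genus $g\ge1$, and let $\rho$ be a smooth conformal metric on $Y$. The {\it (homological) systole} $\sys(\rho)$ is the least length of a closed curve that is non-zero in $H_1(Y,\mathbb Z)$. An upper bound for it is also an upper bound for the length of the shortest non-contractible loop. Throughout, $c,c_0,c_1,\dots$ denote positive absolute constants. The basic estimate is due to Gromov, and to Loewner when $g=1$.

\begin{thm}\label{gromov} {\rm([Gr, 2.C]; see also [BPS])} Every Riemannian metric $\rho$ on a closed orientable surface of genus $g\ge1$ satisfies
$$\sys(\rho)\le c_0\log(g+1)\sqrt{\Area(\rho)/g}.$$
\end{thm}

The arithmetic surfaces of Buser and Sarnak [BS] show that the logarithm is needed in general. For stronger results on hyperelliptic surfaces, see [BPS] and [BMM].

We are concerned with plane curves. Normalize the Fubini--Study metric so that a line has area $\pi$. A smooth curve of degree $d$ in $\PP^2$ then has area $\pi d$, and Theorem \ref{gromov} bounds its systole by $O(\log d/\sqrt d)$. This bound is recorded by Ancona and Gayet [AG], and we know of no better one that is valid for all smooth plane curves. Gayet [Ga] showed that a random curve has a non-contractible loop of length $O(1/\sqrt d)$ with probability bounded away from zero, and [AG] gives probabilistic lower bounds. In the opposite direction, one has the following consequence of Donaldson's transversality theorem in the K\"ahler case.

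\begin{thm}\label{donaldson} {\rm([Do])} For all large $d$ there is a smooth plane curve of degree $d$ whose second fundamental form is $O(\sqrt d)$.
\end{thm}

Embed $\PP^2$ isometrically in a Euclidean space. A closed geodesic on one of these curves then has curvature $O(\sqrt d)$, so by Fenchel's inequality its length is at least a constant times $1/\sqrt d$. Thus the order of the largest systole has been known only up to a factor $\log d$. Our main result closes this gap. It applies to all conformal metrics, and it allows singularities.

\begin{thm}\label{main}
Let $Y$ be the normalization of an irreducible plane curve of degree $d$, and suppose that $Y$ has genus $g\ge1$. Then every conformal metric $\rho$ on $Y$ satisfies
\begin{equation}\label{maineq}
\sys(\rho)\le c\,\log\Big(\frac{d^2}{g}\Big)\sqrt{\frac{\Area(\rho)}{g}}.
\end{equation}
In particular, the Fubini--Study systole of every smooth plane curve of degree $d\ge3$ is $O(1/\sqrt d)$.
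\end{thm}

The last statement is sharp by Theorem \ref{donaldson}. Every curve has a plane model of degree at most $g+2$, so (\ref{maineq}) refines Theorem \ref{gromov}, and the examples of [BS] show that its logarithm cannot be replaced by a function of smaller order. For the hyperbolic metric, (\ref{maineq}) says that $d^2/g$ is at least exponential in the systole, for every plane model. We have made no attempt to optimize the constants.

The method also applies to the images of smooth plane curves.

\begin{thm}\label{cover}
Let $Y$ be a curve of genus $g\ge2$ that is the image of a smooth plane curve under a holomorphic map.

\noindent{\rm(i)} Every conformal metric $\rho$ on $Y$ satisfies $\sys(\rho)\le c\sqrt{\Area(\rho)/g}$.

\noindent{\rm(ii)} For $0<\varepsilon<1$, the hyperbolic metric of $Y$ has at least $(1-\varepsilon)g$ disjoint, homologically independent simple closed geodesics whose lengths are bounded in terms of $\varepsilon$ alone.

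\noindent{\rm(iii)} If $Y$ is the modular curve of a congruence subgroup of $PSL_2(\mathbb Z)$, then $g\le c$.
\end{thm}

By (iii), only finitely many of the curves $X_0(n)$ are covered by smooth plane curves. Hence there is an absolute bound for the degrees of cyclic isogenies, and for the torsion, of elliptic curves with non-constant $j$-invariant over function fields of smooth complex plane curves. Anni, Assaf and Lorenzo Garc\'ia [AAL] proved finiteness for the modular curves that are themselves smooth plane curves. Abramovich [Ab] obtained bounds in terms of the gonality, which is unbounded here.

The proof rests on two auxiliary results. The first turns a linear series of small degree and large dimension into a function of small energy and small support (Proposition \ref{test}). As in the eigenvalue estimate of Bourguignon, Li and Yau [BLY], we begin by balancing the map to projective space; see [Ko] for higher eigenvalues. We then use Lelong's lower bound for the area of a curve in a ball to localize the resulting kernel. The second result uses these functions to cut the curve along a short system of loops into pieces of controlled area (Proposition \ref{cut}). Here we follow the familiar procedure of repeatedly removing small separators from a graph (cf.\ [LT]). Theorem \ref{main} follows by applying Theorem \ref{gromov} to one of the pieces.

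\section{Functions of small energy and small support}

Let $C$ be a compact connected Riemann surface. By a {\it map of type $(N,\delta)$}, where $N\ge2$, we mean a holomorphic map $\varphi:C\to\PP^{N-1}$ whose image lies in no hyperplane and for which $\deg\varphi^*\mathcal O(1)\le\delta$. We write $z(p)\in\mathbb C^N$ for a unit vector representing $\varphi(p)$. In our normalization, the distance between the points represented by unit vectors $z,w$ is $\arccos|\langle z,w\rangle|$. The energy $E(h)=\int_C|\nabla h|^2$ of a function depends only on the conformal structure.

The first lemma is the balancing lemma of [BLY]. We include a proof for the measures that we need.

\begin{lemma}\label{balance}
Let $\varphi$ be of type $(N,\delta)$, and let $\sigma$ be a probability measure on $C$ without atoms. After composing $\varphi$ with a projective transformation, one has
\begin{equation}\label{bal}
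\int_C|\langle z(p),w\rangle|^2\,d\sigma(p)=\frac{\|w\|^2}{N}\quad\text{for all }w\in\mathbb C^N.
\end{equation}
\end{lemma}

\begin{proof}
We claim that $F(T)=\int\log\|Tz\|^2d\sigma$ tends to $+\infty$ as $T\to\infty$ in $SL_N(\mathbb C)$. It suffices to consider a sequence along which $T/\|T\|$ has a limit $S$. Since $Sz(p)=0$ for only finitely many $p$, there are $0<\kappa<1$ and a set of measure at least $1-1/(2N)$ on which eventually $\|Tz\|\ge\kappa\|T\|$. Everywhere we have $\|Tz\|\ge\|T\|^{1-N}$. Hence $F(T)\ge\log\|T\|+2\log\kappa$, which proves the claim.

We may therefore assume that $F$ attains its minimum at the identity. Differentiating gives $\int\langle Hz,z\rangle\,d\sigma=0$ for every traceless Hermitian matrix $H$, and this is equivalent to (\ref{bal}).
\end{proof}

\begin{lemma}\label{lelong}
If $\varphi$ is of type $(N,\delta)$, then $C$ can be partitioned into at most $27\delta$ Borel sets such that $|\langle z(p),z(q)\rangle|^2\ge1/2$ whenever $p$ and $q$ lie in the same set.
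\end{lemma}

\begin{proof}
Consider a ball of radius $r<\pi/2$ centered on $\varphi(C)$. In suitable affine coordinates it is $\{|w|<\tan r\}$, and the K\"ahler form is $\frac i2\partial\bar\partial\log(1+|w|^2)$. By Stokes' theorem, the area of $\varphi(C)$ in the ball is $\cos^2r$ times its Euclidean area. The latter is at least $\pi\tan^2r$ by Lelong's inequality. Thus the ball contains area at least $\pi\sin^2r$, out of a total of at most $\pi\delta$.

Take $r=\pi/16$. A maximal $2r$-separated subset of $\varphi(C)$ has at most $\delta/\sin^2r\le27\delta$ points. The balls of radius $2r$ around these points cover $\varphi(C)$ and have diameter at most $\pi/4$. Their preimages, made disjoint, give the partition.
\end{proof}

\begin{proposition}\label{test}
Suppose that $C$ has a map of type $(N,\delta)$. Let $\sigma$ and $\nu$ be probability measures on $C$, where $\sigma$ has no atoms. Then there is a smooth function $h\ge0$ with $\int h^2d\sigma>0$ such that
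$$\sigma\{h>0\}\le\frac{7000\,\delta}{N^2},\qquad E(h)\le64\pi\delta\int h^2d\sigma,\qquad\int h^2d\nu\le16\int h^2d\sigma.$$
\end{proposition}

\begin{proof}
We may assume (\ref{bal}). Put
$$k(p,q)=|\langle z(p),z(q)\rangle|^2,\qquad b(p)=\int k(p,q)^2\,d\sigma(q),\qquad b_0=\frac1{216\,\delta}.$$
The $\sigma$-integral of $k$ in either variable is $1/N$. For each $q\in C$, consider the smooth function
$$\xi_q(p)=\frac{k(p,q)}{\sqrt{b(p)+b_0}}.$$

We first estimate the size of these functions. The sets in Lemma \ref{lelong} of measure less than $1/(54\delta)$ have total measure at most $1/2$. On each of the other sets, $b\ge b_0$. Since $\int\xi_q^2\,d\sigma(q)=b/(b+b_0)$, we get
\begin{equation}\label{mass}
\int\xi_q(p)^2\,d\sigma(q)\le1,\qquad\iint\xi_q(p)^2\,d\sigma(p)\,d\sigma(q)\ge\frac14.
\end{equation}

Next we estimate their energy. Fix a Borel choice of $z(\cdot)$, choose $z(p)$ smoothly near a given point, and set
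$$Z(p)=\frac{\big(\langle z(p),z(\cdot)\rangle^2,\ \sqrt{b_0}\,z(p)\otimes z(p)\big)}{\sqrt{b(p)+b_0}}\in L^2(\sigma)\oplus(\mathbb C^N\otimes\mathbb C^N).$$
This is a unit vector, proportional to the image of $z(p)\otimes z(p)$ under a fixed injective linear map. So $p\mapsto[Z(p)]$ is a holomorphic map of degree at most $2\delta$ into a finite-dimensional projective space. Its energy $\int_C\|DZ\|^2$, where $DZ=dZ-\langle dZ,Z\rangle Z$, equals twice its area and is therefore at most $4\pi\delta$.

Let $Z_q$ denote the value at $q$ of the first component of $Z$. Then $\xi_q=|Z_q|$. As $\langle dZ,Z\rangle$ is purely imaginary, we have $|\nabla\xi_q|\le|(DZ)_q|$. Hence
\begin{equation}\label{energy}
\int E(\xi_q)\,d\sigma(q)\le4\pi\delta.
\end{equation}

It remains to truncate. Let $\tau=N\sqrt{b_0}/16$. Choose a smooth function $\theta$ on $[0,\infty)$ that vanishes on $[0,\tau/2]$ and satisfies $0\le\theta'\le1$ and $\theta(x)\ge x-\tau$. Put $h_q=\theta(\xi_q)$. If $h_q(p)>0$, then $k(p,q)>Nb_0/32$. By Markov's inequality,
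$$\sigma\{h_q>0\}\le\frac{32}{N^2b_0}\le\frac{7000\,\delta}{N^2}.$$
We have $\theta(x)^2\ge x^2-2\tau x$ and $\iint\xi_q\,d\sigma\,d\sigma\le1/(N\sqrt{b_0})$, so (\ref{mass}) gives $\iint h_q^2\,d\sigma\,d\sigma\ge1/8$. On the other hand, (\ref{mass}) and (\ref{energy}) show that the $\sigma$-average over $q$ of
$$\frac{E(h_q)}{4\pi\delta}+\int h_q^2\,d\nu$$
is at most $2$. Therefore this expression is at most $16\int h_q^2d\sigma$ for some $q$ with $\int h_q^2d\sigma>0$. We take $h=h_q$.
\end{proof}

\section{Cutting a curve into small pieces}

We now pass from functions to decompositions. A {\it multicurve} on $Y$ is a finite union $\Gamma$ of disjoint smooth simple closed curves. Its {\it pieces} are the compact connected surfaces obtained by cutting $Y$ along $\Gamma$. We write $|\cdot|$ for area, $\ell$ for length and $\gamma(P)$ for the genus of a piece $P$.

For the next two statements, fix a holomorphic map $f:C\to Y$ of degree $e\ge1$, a conformal metric on $Y$ of area $\alpha$, and a number $0<\eta<1$. Suppose that $C$ has a map of type $(N,\delta)$ with
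\begin{equation}\label{small}
\delta\le10^{-6}\eta^4e\alpha,\qquad\text{and put}\quad a=\frac{14000\,e\alpha\delta}{N^2}.
\end{equation}

\begin{lemma}\label{cheeger}
For every Borel set $A\subset Y$ with $|A|\ge\eta\alpha/2$, there is an open set $U\subset Y$ with smooth boundary such that
$$0<|U\cap A|\le a/2\qquad\text{and}\qquad\ell(\partial U)\le\tfrac\eta4\,|U\cap A|.$$
\end{lemma}

\begin{proof}
Pull the metric back to $C$. Let $\sigma$ and $\nu$ be the normalized area measures of $f^{-1}(A)$ and of $C$, and let $h$ be given by Proposition \ref{test}. Put $u(y)=\sum_{f(p)=y}h(p)^2$, counting multiplicities. This function is continuous, and it is smooth away from the branch values. We have
$$|A\cap\{u>0\}|\le e|A|\,\sigma\{h>0\}\le a/2,\qquad\int_Au=e|A|\int h^2d\sigma>0.$$
By the Cauchy--Schwarz inequality and (\ref{small}),
$$\int_Y|\nabla u|\le2\Big(e\alpha\int h^2d\nu\Big)^{1/2}E(h)^{1/2}\le\frac{64\sqrt{\pi e\alpha\delta}}{e|A|}\int_Au<\frac\eta4\int_Au.$$
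By the coarea formula, the inequality $\ell(\{u=t\})<\frac\eta4|A\cap\{u>t\}|$ holds for a set of $t>0$ of positive measure. Choose such a $t$ that is a regular value of $u$ and is not attained at a branch value. Then $U=\{u>t\}$ has the required properties.
\end{proof}

\begin{proposition}\label{cut}
Under the assumption {\rm(\ref{small})}, there is a multicurve on $Y$ of length at most $\eta\alpha$ whose pieces of area greater than $a$ have total area at most $\eta\alpha$.
\end{proposition}

\begin{proof}
Call an open set $U$ with smooth boundary {\it admissible} for $A$ if $0<|U\cap A|\le a$ and $\ell(\partial U)\le\frac\eta4|U\cap A|$. Start with $A_0=Y$. As long as $|A_{j-1}|\ge\eta\alpha/2$, admissible sets for $A_{j-1}$ exist by Lemma \ref{cheeger}. Choose one, $U_j$, for which $|U_j\cap A_{j-1}|$ is at least half of the supremum over all of them, and put $A_j=A_{j-1}\setminus U_j$.

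The process stops. Otherwise, apply Lemma \ref{cheeger} to $A_\infty=\bigcap A_j$. The resulting set $U$ is admissible for $A_j$ for all large $j$. So each late step removes area at least $\frac12|U\cap A_\infty|>0$, which is impossible.

Let $A_s$ be the last set, and let $K=\bigcup_{j\le s}\partial U_j$. Then $|A_s|<\eta\alpha/2$ and $\sum\ell(\partial U_j)\le\eta\alpha/4$. Each component of $Y\setminus K$ lies either in $A_s$ or in one of the sets $U_j\cap A_{j-1}$, and the latter have area at most $a$.

To replace $K$ by a multicurve, choose smooth functions $\chi_j:Y\to[0,1]$ that vanish on $\partial U_j$, equal $1$ outside a thin tubular neighborhood of it, and satisfy $\int|\nabla\chi_j|\le3\ell(\partial U_j)$. We take the neighborhoods to have total area less than $\eta\alpha/2$. The product $\chi=\prod\chi_j$ satisfies $\int|\nabla\chi|\le3\eta\alpha/4$. Hence it has a regular value $t\in(0,1)$ for which $\Gamma=\{\chi=t\}$ has length at most $\eta\alpha$. A piece of $\Gamma$ of area greater than $a$ lies in $\{\chi\le t\}$ or in $A_s$, and the proposition follows.
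\end{proof}

The topology of the pieces is controlled by a standard comparison with geodesic subsurfaces.

\begin{lemma}\label{straight}
Let $Y$ have genus at least $2$ and carry its hyperbolic metric. Let $\Gamma$ be a multicurve, and let $\Gamma^*$ be the union of the closed geodesics homotopic to its non-contractible components. Then there is an injection $P^*\mapsto P$ from the pieces of $\Gamma^*$ to those of $\Gamma$ such that
$$|P^*|\le|P|+\ell(\partial P)\qquad\text{and}\qquad\ell(\partial P^*)\le\ell(\partial P).$$
Moreover, every piece $P$ of $\Gamma$ satisfies
\begin{equation}\label{genus}
2\pi\gamma(P)\le|P|+\ell(\partial P).
\end{equation}
\end{lemma}

\begin{proof}
Each contractible component of $\Gamma$ bounds a disc. The area of this disc is at most its boundary length, by the hyperbolic isoperimetric inequality. Any two such discs are nested or disjoint. Delete the contractible components. Each piece $P^+$ of the remaining multicurve consists of one piece $P$ of $\Gamma$ and the maximal discs adjacent to it.

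The pieces $P^+$ other than annuli correspond bijectively to the pieces $P^*$ of $\Gamma^*$, and straightening the boundary deforms $P^+$ onto $P^*$ (see [Bu, \S1.6 and Appendix]). By Stokes' theorem, $|P^*|-|P^+|$ is the signed area swept out by the boundary curves. Lift the homotopy of one boundary curve to the associated annular cover of $Y$, whose metric is $dr^2+\cosh^2r\,dt^2$. There the area form has the primitive $\sinh r\,dt$, which vanishes on the closed geodesic and has norm at most $1$. So the signed area swept out is at most the length of the curve. This proves the bound for $|P^*|$. The bound for $\ell(\partial P^*)$ holds because closed geodesics minimize length in their homotopy classes.

Finally, a piece $P$ of positive genus lies in no disc, so it corresponds to some $P^*$ of the same genus. By Gauss--Bonnet, $|P^*|\ge2\pi\gamma(P)$, which gives (\ref{genus}).
\end{proof}

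\section{Systoles}

We first prove a systolic inequality for an arbitrary linear series, and then specialize to the series cut out by plane curves.

\begin{proposition}\label{general}
There is a constant $c_1\ge2$ with the following property. Let $f:C\to Y$ have degree $e$, where $Y$ has genus $g\ge2$. Suppose that $C$ has a map of type $(N,\delta)$, and that a number $R$ satisfies
\begin{equation}\label{hyp}
\delta\le\frac{eg}{c_1R^4}\qquad\text{and}\qquad R\ge c_1\log\Big(2+\frac{eg\delta}{N^2}\Big).
\end{equation}
Then $\sys(\rho)\le R\sqrt{\Area(\rho)/g}$ for every conformal metric $\rho$ on $Y$.
\end{proposition}

\begin{proof}
Note that $R\ge1$. Scale $\rho$ to have area $g$, and suppose that $\sys(\rho)>R$. We measure lengths and areas in the sum of the metric tensors of $\rho$ and of the hyperbolic metric. This conformal metric has systole greater than $R$, and its area $\alpha$ satisfies $g\le\alpha\le14g$. Inequality (\ref{genus}) remains valid for it.

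Put $\eta=1/(100R)$. If $c_1\ge10^{14}$, then (\ref{small}) holds, and $a\le2\cdot10^5eg\delta/N^2$. Let $\Gamma$ be given by Proposition \ref{cut}, so that $\ell(\Gamma)\le0.14\,g/R$.

We now select a piece. At most $0.14\,g$ components of $\Gamma$ are non-zero in homology. Cutting along such a component lowers the total genus by at most one, while cutting along a separating curve preserves it. Thus $\sum_P\gamma(P)\ge0.86\,g$. By (\ref{genus}), the pieces with $|P|>a$ contribute at most $3\eta\alpha/(2\pi)\le0.07\,g$ to this sum. Those with $\gamma(P)<R\,\ell(\partial P)$ contribute at most $2R\,\ell(\Gamma)\le0.28\,g$. The remaining pieces have total genus at least $g/2$ and total area at most $14g$. Hence one of them, $P$, has genus $\gamma\ge1$ and satisfies
$$|P|\le28\gamma,\qquad|P|\le a,\qquad R\,\ell(\partial P)\le\gamma.$$
By (\ref{genus}) we have $2\pi\gamma\le a+\gamma$, and so $\gamma\le a$.

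Attach a flat cylinder of height $R$ to each boundary circle of $P$. Close the free ends with thin flat discs of the correct perimeters and of total area at most $\gamma$. The result is a closed surface $\widehat P$ of genus $\gamma$ and area at most $30\gamma$. Its metric is continuous, so it is a uniform limit of smooth metrics. By Theorem \ref{gromov}, there is a loop $\beta$, non-zero in $H_1(\widehat P,\mathbb Z)$, with
$$\ell(\beta)\le6c_0\log(1+a)<R.$$
Here the last inequality follows from (\ref{hyp}) if $c_1$ is large enough.

The loop $\beta$ cannot meet one of the added discs, since it would then stay in the union of that disc and its cylinder, which is contractible. Projecting the cylinders onto $\partial P$, we may therefore assume that $\beta\subset P$, without increasing its length. The map $H_1(P)\to H_1(\widehat P)$ is onto, so $\beta$ has non-zero intersection number with some loop in $P$. It follows that $\beta$ is non-zero in $H_1(Y,\mathbb Z)$, a contradiction.
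\end{proof}

\begin{proposition}\label{plane}
Let $C$ be the normalization of an irreducible plane curve of degree $d$, and let $f:C\to Y$ have degree $e$, where $Y$ has genus $g\ge2$. Put $\kappa=2d^2/(eg)$. Then $\kappa>2$, and every conformal metric $\rho$ on $Y$ satisfies
$$\sys(\rho)\le c_2\log\kappa\,\sqrt{\Area(\rho)/g}.$$
\end{proposition}

\begin{proof}
By the Riemann--Hurwitz formula, $eg\le2e(g-1)<d^2$, so $\kappa>2$. Put $R=c_2\log\kappa$. We can choose $c_2$ so large that, for all $\kappa\ge2$,
\begin{equation}\label{choice}
R\ge c_1\log(2+32c_1^3R^{12}\kappa^2)\quad\text{and}\quad R\ge c_0\log(1+c_1^2R^8\kappa).
\end{equation}
Let $m=\lfloor eg/(c_1R^4d)\rfloor$, so that $m<d$.

If $m=0$, then $(eg)^2<c_1^2R^8d^2$, and hence $g\le eg\le c_1^2R^8\kappa$. In this case Theorem \ref{gromov} and (\ref{choice}) give the result.

If $m\ge1$, then no non-zero form of degree $m$ vanishes on the plane curve. So these forms define a map of type $(N,md)$ with $N\ge m^2/2$. Since $m\ge eg/(2c_1R^4d)$, we have
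$$\frac{eg\cdot md}{N^2}\le\frac{4egd}{m^3}\le32c_1^3R^{12}\kappa^2.$$
Thus (\ref{hyp}) holds, and Proposition \ref{general} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $d^2/g>2$. For $g=1$, inequality (\ref{maineq}) follows from Theorem \ref{gromov}. For $g\ge2$, apply Proposition \ref{plane} to the identity map, and note that $\log(2d^2/g)\le2\log(d^2/g)$. If the plane curve is smooth of degree $d\ge3$, then $g\ge d^2/9$. Its Fubini--Study area is $\pi d$, so (\ref{maineq}) bounds its systole by $O(1/\sqrt d)$.
\end{proof}

\begin{remark}
The bound $O(1/\sqrt d)$ also holds in the more general setting of [Ga]. Fix a projective manifold $M$ of dimension $n\ge2$, a K\"ahler metric, an ample line bundle $L$ and a vector bundle $\mathcal E$ of rank $n-1$. Let $Y$ be the zero locus of a transverse holomorphic section of $\mathcal E\otimes L^d$. For large $d$, the Koszul complex and Serre vanishing show that $Y$ is connected and that $H^0(M,L^m)$ injects into $H^0(Y,L^m)$ for $0\le m\le d/2$. Moreover
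$$g\sim\tfrac{n-1}2\,d^n(L^n),\qquad\deg L|_Y\sim d^{n-1}(L^n),\qquad\Area(Y)=O(d^{n-1}).$$
Take $m=\lfloor td\rfloor$ with $t=1/(3c_1R^4)$. For large $d$ we obtain a map with $\delta\le3tg$ and $g\delta/N^2=O_n(t^{1-2n})$. Then (\ref{hyp}) holds with $e=1$ and with $R$ depending only on $n$, so the systole of $Y$ is $O(1/\sqrt d)$.
\end{remark}

\section{Curves covered by smooth plane curves}

To prove Theorem \ref{cover}, we need to know that the Riemann--Hurwitz bound is sharp up to a constant for every map from a smooth plane curve. The following lemma is a variant of [M, Lemma 20.3]. That result uses a plane model of the target, whereas we use a model defined by quadrics.

\begin{lemma}\label{degree}
Let $C$ be a smooth plane curve of degree $d$, and let $f:C\to Y$ have degree $e$, where $Y$ has genus $g\ge2$. Then
\begin{equation}\label{both}
\frac{d^2}{48}<e(g-1)<\frac{d^2}2.
\end{equation}
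\end{lemma}

\begin{proof}
The upper bound follows from the Riemann--Hurwitz formula. Since $g+1\le3(g-1)$, the lower bound will follow from $e(2g+2)>d^2/8$. Suppose that this fails.

A basis $s_0,\dots,s_r$ of sections of a line bundle of degree $2g+2$ embeds $Y$ in $\PP^r$ as an intersection of quadrics [SD]. Put $k=\lceil d/2\rceil-1$. The space of ternary forms of degree $k$ has dimension greater than $d^2/8$. So it contains a form $F_0\ne0$ whose restriction to $C$ vanishes on the divisor of $f^*s_0$. Each $F_0\cdot f^*(s_i/s_0)$ is a holomorphic section of $\mathcal O_C(k)$, and is therefore the restriction of a form $F_i$ of degree $k$.

If a quadric $Q$ contains $Y$, then $Q(F_0,\dots,F_r)$ vanishes on $C$ and has degree $2k<d$, so it is zero. Thus $f$ extends to a rational map from $\PP^2$ to $Y$. Its restriction to a general line is non-constant, which contradicts $g\ge2$.
\end{proof}

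\begin{proof}[Proof of Theorem \ref{cover}]
We keep the notation of Lemma \ref{degree}.

(i) By (\ref{both}) we have $2d^2/(eg)<96$, so this follows from Proposition \ref{plane}.

(ii) Give $Y$ its hyperbolic metric, of area $\alpha=4\pi(g-1)$. By (\ref{both}), $d^2/4<e\alpha<2\pi d^2$. Put $\eta=\varepsilon/30$ and $m=\lfloor10^{-6}\eta^4e\alpha/d\rfloor<d$.

If $m\ge1$, apply Proposition \ref{cut} to the map given by the forms of degree $m$. Since $m\ge10^{-6}\eta^4d/8$, we obtain a multicurve $\Gamma$ with $a=O(\eta^{-12})$. If $m=0$, then $d$, and hence $g$, is bounded in terms of $\varepsilon$. In that case we take $\Gamma=\emptyset$ and $a=\alpha$.

Let $\Gamma^*$ be as in Lemma \ref{straight}. Call a piece $P^*$ {\it good} if the corresponding piece of $\Gamma$ satisfies $\ell(\partial P)\le|P|\le a$. A good piece has area at most $2a$ and boundary length at most $a$. By Bers' theorem for surfaces with geodesic boundary (see [Pa]), it has a pants decomposition whose lengths are bounded in terms of $a$ alone. Decompose the other pieces into pants arbitrarily. By Lemma \ref{straight}, their total area is at most
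$$\eta\alpha+2\ell(\Gamma)+2\ell(\Gamma)\le5\eta\alpha.$$
So they contain at most $10\eta g$ pairs of pants, which have at most $30\eta g=\varepsilon g$ boundary geodesics. The curves of a pants decomposition span a subspace of dimension $g$ in $H_1(Y,\mathbb R)$. The remaining geodesics, all of bounded length, therefore span a subspace of dimension at least $(1-\varepsilon)g$.

(iii) Suppose that $g$ is large, so that $d$ is large too. Use the metric on $Y$ induced from the upper half-plane, with its cusps and cone points. Its area $\alpha$ is at least $4\pi(g-1)$, so $e\alpha>d^2/4$. Apply Proposition \ref{test} to the forms of degree $m=\lfloor10^{-4}d\rfloor$, taking $\sigma=\nu$ to be the normalized pulled-back area measure. Put
$$H(y)=\Big(\sum_{f(p)=y}h(p)^2\Big)^{1/2}.$$
This function is bounded, not identically zero, and locally Lipschitz away from a finite set. By the Cauchy--Schwarz inequality,
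$$E(H)\le E(h)\le\frac{64\pi md}{e\alpha}\int_YH^2<\frac3{32}\int_YH^2.$$
By (\ref{both}), the proportion of the area of $Y$ on which $H>0$ is at most
$$e\,\sigma\{h>0\}\le\frac{28000\,ed}{m^3}=O(1/g).$$
For large $g$ this is at most $1/2$. The mean value $\overline H$ then satisfies $\int(H-\overline H)^2\ge\frac12\int H^2$. Selberg's theorem [Se] states that the first non-zero eigenvalue of a congruence quotient is at least $3/16$. It gives $E(H)\ge\frac3{32}\int H^2$, a contradiction.
\end{proof}

\end{document}
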